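\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,geometry}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[The optimal tail bound under a log-Sobolev inequality]{The optimal Gaussian tail bound under a logarithmic Sobolev inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be a probability measure on a metric space that satisfies the logarithmic Sobolev inequality with the constant of the standard Gaussian measure, and let $Q$ be the standard normal tail function. We prove that $\mu(f\geq \E f+t)\leq 2Q(t)$ for all $1$-Lipschitz functions $f$ and all $t\geq 0$. This improves Herbst's bound $e^{-t^2/2}$ by a factor of order $t$. The constant $2$ is best possible, even in the limit $t\to\infty$. It follows that $\mu$ satisfies the Gaussian isoperimetric bound for the distance between two sets, once their measures are halved. No curvature assumption is made. We also obtain a tail bound of the same form, with $12$ in place of $2$, from the modified log-Sobolev inequalities for Markov chains and product measures.
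\end{abstract}

\maketitle

\section{Introduction and the main results}

The logarithmic Sobolev inequality of Gross \cite{Gross} is a principal source of concentration estimates in spaces whose isoperimetric problem is out of reach. A Borel probability measure $\mu$ on a metric space $(X,d)$ is said to satisfy ${\rm LS}(\sigma^2)$ if
\begin{equation}\label{eq:LS}
\Ent_\mu(g^2)\leq 2\sigma^2\int |\nabla g|^2\,d\mu
\end{equation}
for every bounded Lipschitz function $g$. Here $\Ent_\mu(h)=\E\, h\log h-\E h\log \E h$, the symbol $\E$ denotes the mean with respect to $\mu$, and $|\nabla g|(x)=\limsup_{y\to x}|g(y)-g(x)|/d(x,y)$, with the value $0$ at isolated points. The standard Gaussian measure on $\R^n$ satisfies ${\rm LS}(1)$. The link with concentration is an argument of Herbst, recorded in \cite{DS} and developed in \cite{AMS,BG}; see \cite[Chapter 5]{Ledoux}.

\begin{fact}\label{fact:herbst}
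If $\mu$ satisfies ${\rm LS}(1)$ and $f$ is $1$-Lipschitz, then $f$ is integrable and $\E e^{\lambda(f-\E f)}\leq e^{\lambda^2/2}$ for all $\lambda\in\R$. Hence, for $t\geq 0$,
\begin{equation}\label{eq:herbst}
\mu(f\geq \E f+t)\leq e^{-t^2/2}.
\end{equation}
\end{fact}

Put $\varphi(t)=(2\pi)^{-1/2}e^{-t^2/2}$ and $Q(t)=\int_t^\infty\varphi$. The exponent in \eqref{eq:herbst} is sharp, but the Gaussian tail $Q(t)\sim\varphi(t)/t$ is smaller than $e^{-t^2/2}$ by a factor of order $t$. For sums and martingales with bounded increments, this ``missing factor'' has been recovered; see Talagrand \cite{Talagrand}, Bentkus \cite{Bentkus} and Pinelis \cite{Pinelis}. For the Gaussian measure it can be obtained from isoperimetry \cite{Borell,ST}, from stochastic calculus \cite{CIS}, or from a covariance identity \cite{BGH}, and the isoperimetric approach extends to positive curvature \cite{BL}. As far as we know, it has not been decided whether \eqref{eq:LS} alone yields the missing factor.

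Neither of the usual routes leads to an answer. The bound on the Laplace transform in Fact \ref{fact:herbst} is too weak. Indeed, by the Kearns--Saul inequality (see \cite{BK}) it holds for a Bernoulli variable of parameter $p<\frac12$ multiplied by $\big(\frac{2}{1-2p}\log\frac{1-p}{p}\big)^{1/2}$, and for this variable the two sides of \eqref{eq:herbst}, taken at the upper atom, are equivalent as $p\to0$. Isoperimetry is not available either. By the criterion of \cite{BG}, a density proportional to $|x|^{1/2}e^{-x^2/2}$ satisfies a log-Sobolev inequality, although the half-line $[0,\infty)$ has boundary measure zero. We show that the missing factor is nevertheless always present, and we find the best constant.

\begin{theorem}\label{thm:main}
Let $\mu$ satisfy ${\rm LS}(\sigma^2)$ and let $f:X\to\R$ be $L$-Lipschitz. Then, for every $t\geq0$,
\begin{equation}\label{eq:main}
\mu(f\geq \E f+t)\leq 2\,Q\Big(\frac{t}{\sigma L}\Big)
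\quad\text{and}\quad
\mu(|f-\E f|\geq t)\leq 4\,Q\Big(\frac{t}{\sigma L}\Big).
\end{equation}
\end{theorem}

\begin{remark}
(i) Since $2Q(t)\leq\min\{1,\sqrt{2/\pi}\;t^{-1}\}\,e^{-t^2/2}$, the first bound contains \eqref{eq:herbst} for every $t$.
(ii) An equivalent statement is that $(f-\E f)^+$ is stochastically dominated by $\sigma L|G|$, where $G$ is a standard normal variable.
(iii) For the Gaussian measure, \eqref{eq:main} goes back to Cirel'son, Ibragimov and Sudakov \cite{CIS}. They represent $f-\E f$ as a Brownian motion evaluated at a bounded random time, which uses the Gaussian structure.\qed
\end{remark}

In the Gauss space, the isoperimetric inequality shows that the factor $2$ in \eqref{eq:main} can be replaced by $1+o(1)$ as $t\to\infty$. Under a log-Sobolev inequality it cannot be lowered at all.

\begin{theorem}\label{thm:sharp}
For every $t\geq 3000$ there is a symmetric probability measure $\mu$ on $[-t,t]$ that satisfies ${\rm LS}(1)$ and
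\[
\mu(\{t\})=\mu(\{-t\})\geq\Big(1-\frac{7\log t}{t}\Big)\,2Q(t).
\]
Thus the supremum of $\mu(f\geq\E f+t)$, over all measures satisfying ${\rm LS}(1)$ and all $1$-Lipschitz functions, is equivalent to $2Q(t)$ as $t\to\infty$. For two-sided deviations it is equivalent to $4Q(t)$.
\end{theorem}

One form of the Gaussian isoperimetric inequality says that two sets of Gaussian measures $a,b\in(0,1)$ with $a+b\leq 1$ are at distance at most $Q^{-1}(a)+Q^{-1}(b)$. The two theorems tell us what becomes of this statement under \eqref{eq:LS}.

\begin{corollary}\label{cor:sets}
If $\mu$ satisfies ${\rm LS}(\sigma^2)$ and $A,B\subset X$ are Borel sets of positive measure, then
\begin{equation}\label{eq:sets}
\dist(A,B)\leq\sigma\,Q^{-1}\Big(\frac{\mu(A)}2\Big)+\sigma\,Q^{-1}\Big(\frac{\mu(B)}2\Big).
\end{equation}
The statement becomes false if the two denominators are replaced by a smaller constant.
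\end{corollary}

To prove Theorem \ref{thm:main} we run Herbst's argument for a truncation $\min\{f,a\}$. Truncating keeps the set $\{f\geq a\}$ and does not increase the mean. This observation identifies the extremal functions for deviation from the mean in the work of Aubrun, Jenkinson and Szarek \cite[Section 3.1]{AJS}; see also \cite{Dz}. For us it has a second benefit: the gradient vanishes on the tail event, so the tail probability enters Herbst's differential inequality. We then show that Brownian motion with an absorbing barrier satisfies the opposite differential inequality. Theorem \ref{thm:sharp} is proved by the variational method of Rothaus \cite{Rothaus1,Rothaus2}. Section \ref{sec:discrete} treats discrete gradients.

\section{The tail bound: proof of Theorem \ref{thm:main}}\label{sec:main}

After replacing $d$ by $d/\sigma$ and $f$ by $f/(\sigma L)$, we may assume that $\sigma=L=1$. It is enough to prove that
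\begin{equation}\label{eq:goal}
p:=\mu(f>\E f+t)\leq 2Q(t)\qquad\text{for all } t>0 .
\end{equation}
Indeed, the non-strict event is then handled by the continuity of $Q$, the case $t=0$ is trivial, and the two-sided bound follows by considering $f$ and $-f$.

Fix $t>0$ and put $u=(\E f+t-f)^+$. Then $u\geq 0$ and $t\leq\E u<\infty$. Moreover, $|\nabla u|\leq1$ everywhere, while $u=|\nabla u|=0$ on the open set $\{f>\E f+t\}$. For $\lambda>0$ the function $g=e^{-\lambda u/2}$ is bounded and Lipschitz, so \eqref{eq:LS} gives
\begin{equation}\label{eq:trunc}
\Ent_\mu(e^{-\lambda u})\leq\frac{\lambda^2}2\big(\E e^{-\lambda u}-p\big).
\end{equation}
We compare $u$ with the following random variable. Let $U$ be the position at time $1$ of a Brownian motion that starts at $t$ and is absorbed at $0$. By optional stopping and the reflection principle,
\[
\E U=t,\qquad \P(U=0)=p_0:=2Q(t).
\]

\begin{proposition}\label{prop:reverse}
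For all $\lambda>0$,
\begin{equation}\label{eq:reverse}
\Ent(e^{-\lambda U})\geq\frac{\lambda^2}2\big(\E e^{-\lambda U}-p_0\big).
\end{equation}
\end{proposition}

\begin{proof}
Let $U_{x,s}$ be the position at time $s>0$ of the absorbed Brownian motion started at $x\geq0$, and let $Y(x,s,\lambda)=\E e^{-\lambda U_{x,s}}$. Write $\gamma_s(x)=s^{-1/2}\varphi(x/\sqrt s)$ for the heat kernel. The reflection principle gives $Y=P+A-B$, where
\[
P=2Q\Big(\frac{x}{\sqrt s}\Big),\qquad
A=\int_0^\infty e^{-\lambda y}\gamma_s(y-x)\,dy,\qquad
B=\int_0^\infty e^{-\lambda y}\gamma_s(y+x)\,dy .
\]
All three functions are annihilated by $\mathcal H=\partial_s-\frac12\partial_x^2$. We have $\partial_xP=-2\gamma_s(x)$ and, integrating by parts, $\partial_xA=\gamma_s(x)-\lambda A$ and $\partial_xB=-\gamma_s(x)+\lambda B$. Denoting partial derivatives of $Y$ by subscripts, we get
\begin{equation}\label{eq:derivs}
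Y_x=-\lambda(A+B),\qquad Y_s=\frac12Y_{xx}=\frac{\lambda^2}2(A-B)=\frac{\lambda^2}{2}(Y-P).
\end{equation}
As a function of $x$, the sum $A+B$ is the convolution of $\gamma_s$ with $e^{-\lambda|\cdot|}$, and $Y=\lambda\int_x^\infty(A+B)$. Convolutions and tail integrals of log-concave functions are log-concave \cite{Prekopa}. Therefore $Y$ is log-concave in $x$, that is,
\begin{equation}\label{eq:logconcave}
Y\,Y_{xx}\leq Y_x^2 .
\end{equation}

By Brownian scaling, $Y(x,s,c\lambda)=Y(cx,c^2s,\lambda)$, whence $\lambda Y_\lambda=xY_x+2sY_s$. The entropy of $e^{-\lambda U_{x,s}}$ equals $\lambda Y_\lambda-Y\log Y$. In view of \eqref{eq:derivs}, the left side of \eqref{eq:reverse} minus the right side is the value at $(x,s)=(t,1)$ of
\[
W:=xY_x+sY_s-Y\log Y=-\lambda x(A+B)+\frac{\lambda^2s}2(A-B)-Y\log Y .
\]
We show that $W\geq0$ for fixed $\lambda$. Since
\[
\mathcal H(xY_x)=-Y_{xx},\qquad \mathcal H(sY_s)=\frac12Y_{xx},\qquad \mathcal H(Y\log Y)=-\frac{Y_x^2}{2Y},
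\]
inequality \eqref{eq:logconcave} yields
\[
\mathcal HW=\frac12\Big(\frac{Y_x^2}Y-Y_{xx}\Big)\geq0\qquad\text{on }(0,\infty)\times(0,1].
\]
It remains to examine the parabolic boundary. Note that $0\leq B\leq A$ and $A+B\leq1$.

\smallskip\noindent
$\bullet$ At $x=0$ we have $A=B$ and $Y=1$, so $W=0$.

\noindent
$\bullet$ As $(x,s)\to(x_0,0)$ with $x_0>0$, we have $P,B\to0$ and $A\to e^{-\lambda x_0}$, so $W\to0$.

\noindent
$\bullet$ As $(x,s)\to(0,0)$, again $W\to0$, because $|1-Y|\leq\lambda x$ by \eqref{eq:derivs}.

\noindent
$\bullet$ As $x\to\infty$, we have $W\to0$ uniformly in $s\leq1$, because $A\leq e^{\lambda^2/2-\lambda x}$ and $P\leq2Q(x)$.

\smallskip\noindent
The weak maximum principle now shows that $W\geq0$ on $[0,\infty)\times(0,1]$.
\end{proof}

We return to \eqref{eq:goal} and suppose that $p>p_0$. For $\lambda>0$ define
\[
k(\lambda)=-\frac1\lambda\log\E e^{-\lambda u},\qquad k_0(\lambda)=-\frac1\lambda\log\E e^{-\lambda U}.
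\]
These functions are smooth and nonnegative, with $k(0^+)=\E u\geq t=k_0(0^+)$. Since $k'=-\Ent_\mu(e^{-\lambda u})/(\lambda^2\,\E e^{-\lambda u})$, and likewise for $k_0$, inequalities \eqref{eq:trunc} and \eqref{eq:reverse} read
\[
k'\geq-\frac12+\frac p2\,e^{\lambda k},\qquad k_0'\leq-\frac12+\frac{p_0}2\,e^{\lambda k_0}.
\]
Hence $D=k-k_0$ satisfies
\begin{equation}\label{eq:gronwall}
D'\geq\frac{p-p_0}2\,e^{\lambda k}+\frac{p_0}2\big(e^{\lambda k}-e^{\lambda k_0}\big)\geq\frac{p-p_0}2+c(\lambda)D,
\end{equation}
where $c(\lambda)=\frac{p_0\lambda}2\int_0^1e^{\lambda(k_0+\theta D)}d\theta$ is positive, continuous and bounded near $0$. The function $D(\lambda)\exp(-\int_0^\lambda c)$ is therefore increasing, and its limit at $0$ is nonnegative. So $D\geq0$, and \eqref{eq:gronwall} then gives $D(\lambda)\geq(p-p_0)\lambda/2$. However, $\E e^{-\lambda u}\geq p$, so that $D(\lambda)\leq k(\lambda)\leq\lambda^{-1}\log(1/p)$. For large $\lambda$ this is a contradiction, and Theorem \ref{thm:main} follows. \qed

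\section{Optimality: proofs of Theorem \ref{thm:sharp} and Corollary \ref{cor:sets}}\label{sec:sharp}

Projecting the standard Gaussian measure onto $[-T,T]$ produces a measure that satisfies ${\rm LS}(1)$ and has atoms of mass $Q(T)\sim\varphi(T)/T$ at the endpoints. We will show that these atoms can be nearly doubled while the log-Sobolev constant changes by only $O(T^{-3})$. High accuracy is necessary, since a change of order $T^{-2}$ would alter the tail bound at $T$ by a constant factor.

\subsection{Doubling the atoms: proof of Theorem \ref{thm:sharp}}
For $T\geq3000$ put
\begin{equation}\label{eq:params}
\delta=\frac{6\log T}T,\qquad \beta=T^{-3},\qquad \sigma^2=\frac1{1-\beta},\qquad m=\frac{2\varphi(T)}{(1+\delta)T}.
\end{equation}
Let $\nu$ be the probability measure with density $\varphi/Z$ on $(-T,T)$ and atoms of mass $m/Z$ at $\pm T$, where $Z=1-2Q(T)+2m$.

\begin{proposition}\label{prop:example}
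Every $g\in H^1(-T,T)$, extended continuously to the endpoints, satisfies
\[
\Ent_\nu(g^2)\leq\frac{2\sigma^2}Z\int_{-T}^Tg'(x)^2\varphi(x)\,dx .
\]
In particular, $\nu$ satisfies ${\rm LS}(\sigma^2)$.
\end{proposition}

By homogeneity, we have to show that the functional
\[
J(g)=\frac{2\sigma^2}Z\int_{-T}^Tg'^2\varphi\,dx-\int g^2\log g^2\,d\nu
\]
is nonnegative on $\mathcal S=\{g\in H^1(-T,T):\int g^2d\nu=1\}$. We need two lemmas, which are proved in Appendices \ref{app:minimizer} and \ref{app:ode}.

\begin{lemma}\label{lem:minimizer}
The minimum of $J$ on $\mathcal S$ is attained at a positive function. If $g$ is any positive minimizer, then $g$ is smooth on $[-T,T]$, and $v=(\log g^2)'$ satisfies
\begin{equation}\label{eq:ode}
v''=(x-v)v'+\beta v,\qquad v'(T)=\tfrac12\,v(T)\big((1-\delta)T-v(T)\big).
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:ode}
If $v\in C^2[T-1,T]$ satisfies \eqref{eq:ode}, then $vv'\leq0$ at some point of $[T-1,T]$.
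\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:example}]
Take $g$ and $v$ as in Lemma \ref{lem:minimizer}. Lemma \ref{lem:ode} provides $x_+\in[T-1,T]$ with $(vv')(x_+)\leq0$. The function $g(-x)$ is also a positive minimizer, with $-v(-x)$ in the role of $v$. So there is also $x_-\in[-T,-T+1]$ with $(vv')(x_-)\geq0$.

Let $h=g^2\varphi$. Since $h'/h=v-x$, the differential equation in \eqref{eq:ode} says that $(hv')'=\beta hv$. Consequently,
\[
\int_{x_-}^{x_+}h\,(v'^2+\beta v^2)\,dx=(hvv')(x_+)-(hvv')(x_-)\leq0 .
\]
Thus $v$ vanishes on $[x_-,x_+]$ and, by uniqueness for the differential equation, on all of $[-T,T]$. It follows that $g\equiv1$ and $\min_{\mathcal S}J=0$.
\end{proof}

Given $t\geq3000$, choose $T>t$ with $T^2-1/T=t^2$, which means that $T/\sigma=t$. Let $\mu$ be the image of $\nu$ under $x\mapsto x/\sigma$. This is a symmetric measure on $[-t,t]$, and it satisfies ${\rm LS}(1)$ by Proposition \ref{prop:example}. We have $\varphi(T)=\varphi(t)e^{-1/(2T)}\geq tQ(t)e^{-1/(2T)}$ and $Z\leq1+2m$. Therefore
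\[
\frac{\mu(\{t\})}{2Q(t)}\geq\frac{\sqrt{1-\beta}\;e^{-1/(2T)}}{(1+\delta)(1+2m)}
\geq1-\beta-\frac1{2T}-\delta-2m\geq1-\frac{7\log T}T\geq 1-\frac{7\log t}t .
\]
The last two assertions of Theorem \ref{thm:sharp} follow from Theorem \ref{thm:main} and the choice $f(x)=x$. \qed

\begin{remark}
The atoms are only a convenience. The convolution of $\mu$ with a centered Gaussian measure of variance $\varepsilon$ satisfies ${\rm LS}(1+\varepsilon)$, by tensorization. Letting $\varepsilon\to0$, we see that the constants in \eqref{eq:main} are also optimal among smooth positive densities on $\R$.\qed
\end{remark}

\subsection{The distance between two sets: proof of Corollary \ref{cor:sets}}
Assume that $\sigma=1$ and let $f=\dist(\cdot,A)$. Since $f$ vanishes on $A$, Theorem \ref{thm:main} applied to $-f$ gives $\mu(A)\leq2Q(\E f)$, that is,
\[
\E f\leq Q^{-1}(\mu(A)/2).
\]
Since $f\geq\dist(A,B)$ on $B$, we also have
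\[
\dist(A,B)-\E f\leq Q^{-1}(\mu(B)/2).
\]
Indeed, this follows from Theorem \ref{thm:main} if the left side is nonnegative, and it is trivial otherwise. Adding the two inequalities proves \eqref{eq:sets}.

Now let $0<c<2$, take $\mu$ from Theorem \ref{thm:sharp}, and put $A=\{-t\}$, $B=\{t\}$. For large $t$ we have $Q(t)<\mu(A)/c=\mu(B)/c<1$. Hence $Q^{-1}(\mu(A)/c)+Q^{-1}(\mu(B)/c)<2t=\dist(A,B)$. \qed

\section{Markov chains and product measures}\label{sec:discrete}

Many applications of Herbst's argument involve discrete gradients. We consider the two most common settings. In each of them, $v$ is a positive number.

\smallskip\noindent
{\bf (M)} The measure $\mu$ is reversible for a Markov chain with rates $q(x,y)$ on a finite set, and it satisfies the modified log-Sobolev inequality
\[
\alpha\Ent_\mu(e^g)\leq\frac12\sum_{x,y}\mu(x)q(x,y)\big(g(x)-g(y)\big)\big(e^{g(x)}-e^{g(y)}\big)
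\]
for some $\alpha>0$ and all $g$. The function $f$ satisfies $\frac2\alpha\sum_yq(x,y)\big((f(x)-f(y))^+\big)^2\leq v$ for all $x$.

\smallskip\noindent
{\bf (P)} The measure $\mu$ is a product of $n$ probability measures. The function $f$ is bounded and measurable, and $\sum_{i=1}^n(f-f_i)^2\leq v$. Here $f_i$ is the infimum of $f$ over the $i$-th variable, which we assume to be measurable.

\smallskip
In both settings the known bound is $\mu(f\geq\E f+t)\leq e^{-t^2/(2v)}$; see \cite[Section 2.4]{HS} for (M), and \cite{Maurer} or \cite[Theorem 6.7]{BLM} for (P). Setting (M) covers strongly Rayleigh measures and random bases of matroids \cite{HS,CGM}. Setting (P), with $v=1$, covers convex $1$-Lipschitz functions of independent variables with values in $[0,1]$.

\begin{theorem}\label{thm:discrete}
In either of the settings {\rm (M)} and {\rm (P)}, for every $t\geq0$,
\[
\mu(f\geq\E f+t)\leq12\,Q(t/\sqrt v).
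\]
\end{theorem}

\begin{proof}
Normalize so that $v=1$ and $\E f=0$, and put $\psi(z)=\min\{z^2,2z\}$ for $z\geq0$. We claim that there are finitely many nonnegative functions $c_j,s_j$ such that $\sum_jc_js_j^2\leq1$ and
\begin{equation}\label{eq:common}
\Ent_\mu\big(e^{\theta(f)}\big)\leq\frac12\,\E\Big[e^{\theta(f)}\sum_jc_j\,\psi\big(\theta(f)-\theta(f-s_j)\big)\Big]
\end{equation}
for every continuous nondecreasing $\theta:\R\to\R$.

In setting (M), reversibility turns the right side of the modified log-Sobolev inequality into $\sum_{x,y}\mu(x)q(x,y)e^{g(x)}z(1-e^{-z})$, where $z=(g(x)-g(y))^+$. Since $z(1-e^{-z})\leq\psi(z)$, we may take $c_y(x)=2q(x,y)/\alpha$ and $s_y(x)=(f(x)-f(y))^+$. In setting (P) we use \cite[Theorem 6.6]{BLM}. It states that $\Ent_\mu(e^g)\leq\sum_i\E\big[e^g(e^{-z_i}+z_i-1)\big]$ whenever $z_i=g-g_i$ and $g_i$ does not depend on the $i$-th variable. We choose $g_i=\theta(f_i)$. Since $e^{-z}+z-1\leq\psi(z)/2$ for $z\geq0$, we may take $c_i=1$ and $s_i=f-f_i$. This proves the claim.

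Recall that $\varphi/Q$ is increasing and that $\varphi(t)\leq(t+1/t)Q(t)$ for $t>0$. For $t\leq4$ we thus have $e^{-t^2/2}\leq\frac{17}4\sqrt{2\pi}\,Q(t)<12\,Q(t)$, and the known bound suffices.

Let $t>4$ and $p=\mu(f\geq t)$. A discrete gradient of a truncated function need not vanish above the truncation level, so we truncate slightly below $t$. Write $t=a+r$ with $a>3.8$ and $r=1/(2a)$, and take $\theta(y)=\lambda\min\{y,a\}$ with $\lambda>0$. The argument of $\psi$ in \eqref{eq:common} is always at most $\lambda s_j$, and on the event $\{f\geq t\}$ it is at most $\lambda(s_j-r)^+$. For $z,\rho\geq0$ we have $(1+\rho)\psi(z)\leq z^2+2\rho z\leq(z+\rho)^2$, and so
\[
\psi\big(\lambda(s_j-r)^+\big)\leq\frac{\lambda^2s_j^2}{1+\lambda r}.
\]
With $F(\lambda)=\E e^{\lambda\min\{f,a\}}$, inequality \eqref{eq:common} therefore gives
\begin{equation}\label{eq:discreteode}
\lambda F'-F\log F\leq\frac{\lambda^2}2\Big(F-\frac{\lambda r}{1+\lambda r}\,p\,e^{\lambda a}\Big).
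\end{equation}
In particular $(\lambda^{-1}\log F)'\leq\frac12$. Since $\E\min\{f,a\}\leq0$, it follows that $w:=Fe^{-\lambda^2/2}\leq1$. In terms of $w$, inequality \eqref{eq:discreteode} becomes
\[
w'\leq\frac{w\log w}\lambda-\frac p2\,\chi(\lambda)\,e^{\lambda a-\lambda^2/2},
\qquad\text{where }\ \chi(\lambda)=\frac{r(\lambda^+)^2}{1+r\lambda^+}.
\]
The first term on the right is nonpositive, $w(0)=1$, and $w>0$. We integrate over $(0,\infty)$ and apply Jensen's inequality to the convex function $\chi$:
\[
1\geq\frac p{2\varphi(a)}\int_\R\chi(\lambda)\varphi(\lambda-a)\,d\lambda\geq\frac{p\,\chi(a)}{2\varphi(a)}=\frac{p\,a}{6\varphi(a)} .
\]
Finally, $t^2-a^2=1+r^2<1.02$ and $t+1/t\leq a+3/(2a)$, so
\[
p\leq\frac{6\,e^{0.51}\varphi(t)}a\leq6\,e^{0.51}\Big(1+\frac3{2a^2}\Big)Q(t)<12\,Q(t).\qedhere
\]
\end{proof}

Only the numerical factor in Theorem \ref{thm:discrete} can be improved. To see this, let $S$ be a sum of $N^2$ independent Bernoulli variables of parameter $1/N$, and let $f=\min\{S,K\}$ with $K=\lfloor N+N^{2/3}\rfloor$. Then (P) holds with $v=K$, and $(f-\E f)/\sqrt v$ is asymptotically standard normal. We do not know the best value of that factor.

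Two further questions remain open in the setting of Theorem \ref{thm:main}. One is the exact supremum of $\mu(f\geq\E f+t)$ at a fixed $t$, which we have determined only asymptotically. The other is the sharp bound for deviations from the median, since our examples show that \eqref{eq:sets} is optimal only when both sets are small.

\section{Appendix}

\subsection{Proof of Lemma \ref{lem:minimizer}}\label{app:minimizer}
The density $\varphi$ is bounded below on $[-T,T]$. By the Sobolev embedding there is $C=C(T)$ such that, for $g\in\mathcal S$,
\[
\int g^2\log g^2\,d\nu\leq\log\|g\|_\infty^2\leq\log\Big(C+C\int_{-T}^Tg'^2\,dx\Big).
\]
Hence $J$ is bounded below on $\mathcal S$, and minimizing sequences are bounded in $H^1$. A subsequence converges weakly in $H^1$ and uniformly, and its limit $g$ is a minimizer. Since $J(|g|)=J(g)$, we may assume that $g\geq0$.

Let $g$ be any nonnegative minimizer. The function $y\mapsto y^2\log y^2$ is $C^1$, so there is a Lagrange multiplier $c\in\R$ such that
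\[
\frac{2\sigma^2}Z\int_{-T}^Tg'\eta'\varphi\,dx=\int g\,(\log g^2+c)\,\eta\,d\nu\qquad\text{for all }\eta\in H^1(-T,T).
\]
It follows that $g\in C^2[-T,T]$ and
\begin{align}
2\sigma^2(g''-xg')&=-g\,(\log g^2+c)&&\text{on }[-T,T],\label{eq:EL}\\
\pm2\sigma^2\varphi(T)\,g'&=m\,g\,(\log g^2+c)&&\text{at }\pm T.\label{eq:BC}
\end{align}
Suppose that $g(x_0)=0$. Then $g'(x_0)=0$: at an interior point because $g\geq0$, and at an endpoint by \eqref{eq:BC}. Near $0$, the function $y\log y^2$ has modulus of continuity $O(r\log(1/r))$. Osgood's uniqueness theorem thus applies to \eqref{eq:EL} and gives $g\equiv0$, which is impossible. So $g$ is positive, and hence smooth.

With $v=2g'/g$, equation \eqref{eq:EL} takes the form
\begin{equation}\label{eq:riccati}
v'+\tfrac12v^2-xv=-\sigma^{-2}(\log g^2+c).
\end{equation}
Differentiating, and using $1-\sigma^{-2}=\beta$, we obtain the first equation in \eqref{eq:ode}. By \eqref{eq:BC} and \eqref{eq:params}, the right side of \eqref{eq:riccati} at $x=T$ equals $-\varphi(T)v(T)/m=-\frac12(1+\delta)T\,v(T)$. This gives the second equation. \qed

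\subsection{Proof of Lemma \ref{lem:ode}}\label{app:ode}
Suppose that $vv'>0$ throughout $I=[T-1,T]$. Put $V=v(T)$, $w=v/V$ and $w_0=w(T-1)$. Then $w'>0$ and $0<w_0\leq w\leq w(T)=1$ on $I$, and
\begin{equation}\label{eq:w}
w''=(x-Vw)w'+\beta w,\qquad w'(T)=\tfrac12\big((1-\delta)T-V\big).
\end{equation}
In particular, $V<(1-\delta)T$. Integrating the inequality $w''\geq(T-1-Vw)w'$ over $I$, and using $w'(T-1)>0$, we get
\[
w'(T)>(T-1)(1-w_0)-\tfrac12V(1-w_0^2).
\]
We insert the value of $w'(T)$ from \eqref{eq:w}. Since $\delta T\geq2$, the result is
\begin{equation}\label{eq:w0}
w_0\big(T-1-\tfrac12Vw_0\big)>\tfrac12(1+\delta)T-1\geq\tfrac12T .
\end{equation}
Let $b=\min_{x\in I}\big(x-Vw(x)\big)$. We claim that
\begin{equation}\label{eq:b}
b\geq5\log T\qquad\text{and}\qquad w'(T)\leq b^3w_0 .
\end{equation}

\smallskip\noindent
{\em Case $1^\circ$}: $V>0$. Here $b\geq T-1-V>\delta T-1\geq5\log T$. Next, \eqref{eq:w0} gives $w_0>\frac12$, while $w'(T)\leq\frac12(b+1-\delta T)\leq b/2$. This proves \eqref{eq:b}.

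\smallskip\noindent
{\em Case $2^\circ$}: $V<0$. Now $x-Vw$ is increasing, so $b=T-1+|V|w_0\geq T-1\geq5\log T$. By \eqref{eq:w0}, $bw_0>T/2\geq1$. Hence $|V|\leq b/w_0\leq b^2$, and $w'(T)\leq\frac12(T+b^2)\leq b^2\leq b^3w_0$. This proves \eqref{eq:b} again.

\smallskip
On the other hand, \eqref{eq:w} shows that $w''\geq bw'+\beta w_0$ on $I$. Together with $w'(T-1)>0$, this gives
\[
w'(T)\geq\beta w_0\,\frac{e^b-1}b .
\]
Comparing with \eqref{eq:b}, we find that $e^b-1\leq b^4T^3\leq b^4e^{3b/5}$, and so $e^{2b/5}\leq2b^4$. But $b\geq5\log3000>40$, the ratio $e^{2b/5}/b^4$ is increasing for $b\geq10$, and $e^{16}>8\cdot10^6>2\cdot40^4$. This contradiction proves the lemma. \qed

\begin{thebibliography}{99}

\bibitem{AMS} S. Aida, T. Masuda and I. Shigekawa, \emph{Logarithmic Sobolev inequalities and exponential integrability}, J. Funct. Anal. 126 (1994), 83--101.

\bibitem{AJS} G. Aubrun, J. Jenkinson and S. J. Szarek, \emph{Optimal constants in concentration inequalities on the sphere and in the Gauss space}, arXiv:2406.13581 (2024).

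\bibitem{BL} D. Bakry and M. Ledoux, \emph{L\'evy--Gromov's isoperimetric inequality for an infinite dimensional diffusion generator}, Invent. Math. 123 (1996), 259--281.

\bibitem{Bentkus} V. Bentkus, \emph{On Hoeffding's inequalities}, Ann. Probab. 32 (2004), 1650--1673.

\bibitem{BK} D. Berend and A. Kontorovich, \emph{On the concentration of the missing mass}, Electron. Commun. Probab. 18 (2013).

\bibitem{BG} S. G. Bobkov and F. G\"otze, \emph{Exponential integrability and transportation cost related to logarithmic Sobolev inequalities}, J. Funct. Anal. 163 (1999), 1--28.

\bibitem{BGH} S. G. Bobkov, F. G\"otze and C. Houdr\'e, \emph{On Gaussian and Bernoulli covariance representations}, Bernoulli 7 (2001), 439--451.

\bibitem{Borell} C. Borell, \emph{The Brunn--Minkowski inequality in Gauss space}, Invent. Math. 30 (1975), 207--216.

\bibitem{BLM} S. Boucheron, G. Lugosi and P. Massart, \emph{Concentration inequalities: a nonasymptotic theory of independence}, Oxford University Press, 2013.

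\bibitem{CIS} B. S. Cirel'son, I. A. Ibragimov and V. N. Sudakov, \emph{Norms of Gaussian sample functions}, Lecture Notes in Math. 550, Springer, 1976, 20--41.

\bibitem{CGM} M. Cryan, H. Guo and G. Mousa, \emph{Modified log-Sobolev inequalities for strongly log-concave distributions}, Ann. Probab. 49 (2021); arXiv:1903.06081.

\bibitem{DS} E. B. Davies and B. Simon, \emph{Ultracontractivity and the heat kernel for Schr\"odinger operators and Dirichlet Laplacians}, J. Funct. Anal. 59 (1984), 335--395.

\bibitem{Dz} D. Dzindzalieta, \emph{Extremal Lipschitz functions in the deviation inequalities from the mean}, Electron. Commun. Probab. 18 (2013).

\bibitem{Gross} L. Gross, \emph{Logarithmic Sobolev inequalities}, Amer. J. Math. 97 (1975), 1061--1083.

\bibitem{HS} J. Hermon and J. Salez, \emph{Modified log-Sobolev inequalities for strong-Rayleigh measures}, Ann. Appl. Probab. 33 (2023); arXiv:1902.02775.

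\bibitem{Ledoux} M. Ledoux, \emph{The concentration of measure phenomenon}, Math. Surveys Monogr. 89, Amer. Math. Soc., 2001.

\bibitem{Maurer} A. Maurer, \emph{Concentration inequalities for functions of independent variables}, Random Structures Algorithms 29 (2006), 121--138.

\bibitem{Pinelis} I. Pinelis, \emph{On normal domination of (super)martingales}, Electron. J. Probab. 11 (2006), 1049--1070.

\bibitem{Prekopa} A. Pr\'ekopa, \emph{On logarithmic concave measures and functions}, Acta Sci. Math. (Szeged) 34 (1973), 335--343.

\bibitem{Rothaus1} O. S. Rothaus, \emph{Logarithmic Sobolev inequalities and the spectrum of Sturm--Liouville operators}, J. Funct. Anal. 39 (1980), 42--56.

\bibitem{Rothaus2} O. S. Rothaus, \emph{Hypercontractivity and the Bakry--Emery criterion for compact Lie groups}, J. Funct. Anal. 65 (1986), 358--367.

\bibitem{ST} V. N. Sudakov and B. S. Tsirel'son, \emph{Extremal properties of half-spaces for spherically invariant measures}, J. Soviet Math. 9 (1978), 9--18.

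\bibitem{Talagrand} M. Talagrand, \emph{The missing factor in Hoeffding's inequalities}, Ann. Inst. H. Poincar\'e Probab. Statist. 31 (1995), 689--702.

\end{thebibliography}
\end{document}
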